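\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hZ}{\widehat{\mathbb{Z}}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\pf}{\noindent Proof: \ }
\newcommand{\epf}{\hfill$\spadesuit$\vspace{.15in}}

\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{pro}[lma]{Proposition}
\newtheorem{ntt}{Notation}

\begin{document}

\title{A Non Conventional Ergodic Theorem for Nilpotent Group Actions at Almost All Scales}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For transformations generating a nilpotent group of any step, non conventional averages along polynomials of distinct degrees converge at almost every point, along a set of lengths of logarithmic density one, to an explicit limit. The proof rests on an inverse theorem with quasi-polynomial bounds. This also gives a doubly exponential bound for nilpotent multiple recurrence along distinct powers.
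\end{abstract}

\section{Introduction}

Let $T_1,\ldots,T_k$ be invertible measure preserving transformations of a probability space $(X,\mu)$ which generate a nilpotent group, and let $P_1,\ldots,P_k\in\Z[n]$. Consider the averages
\begin{equation}\label{e:avg}
 A_N(f_1,\ldots,f_k)(x)=\frac1N\sum_{n=1}^N\prod_{i=1}^k f_i(T_i^{P_i(n)}x).
\end{equation}
Their study goes back to Furstenberg \cite{F}. The corresponding recurrence theorem is due to Leibman \cite{L}, and Walsh \cite{W} proved convergence in $L^2$. The Furstenberg--Bergelson--Leibman conjecture \cite{BL} predicts convergence almost everywhere.

For powers of one transformation, Bourgain \cite{Bo1,Bo2} treated one polynomial iterate and two linear ones. Krause, Mirek and Tao \cite{KMT} treated one linear and one nonlinear iterate. A recent preprint \cite{O} deals with $T^n,\ldots,T^{kn}$ for mixing $T$. On nilsystems, Lesigne \cite{Le} and Ziegler \cite{Z} obtained pointwise convergence together with a formula for the limit.

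Much less is known when the transformations do not commute. Ionescu, Magyar, Mirek and Szarek \cite{IMMS} proved pointwise convergence for one function and groups of step $2$. For step $2$ and polynomials of distinct degrees, Koutsogiannis, Kuca and Sun \cite{KKS} identified the $L^2$ limit. We study the pointwise behavior of (\ref{e:avg}) for any number of functions and any step.

\subsection{Statement of Results}

Throughout, the $P_i$ have degrees $1\le d_1<\dots<d_k=d$. Constants may depend on the $P_i$ and on the step of the group, but not on the system. The commutative case was settled in \cite{KMPWW}:

\begin{thm}(Kosz, Mirek, Peluse, Wan, Wright)\label{comm}
If the $T_i$ commute and $f_i\in L^\infty$, then the averages (\ref{e:avg}) converge almost everywhere.
\end{thm}

Write $Tf=f\circ T$, let $I(T)$ be the $\sigma$-algebra of $T$-invariant sets, and put
\[
 A^{(q)}=\frac1q\sum_{n=1}^q\prod_{i=1}^kT_i^{P_i(n)}\E(f_i\,|\,I(T_i^q)),
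 \qquad A_\infty=\lim_{r\to\infty}A^{(r!)} .
\]
The limit exists in $L^2$, since the conditional expectations converge. If the $T_i$ are totally ergodic it equals $\prod\int f_i$.

\begin{thm}\label{main}
Let $T_1,\ldots,T_k$ generate a nilpotent group, and let $f_i\in L^\infty$. For each $j$ let $\nu_j$ be a probability measure on the integers in $[2^{2^j},2^{2^{j+1}})$. Then for almost all $x$
\begin{equation}\label{e:main}
 \lim_{j\to\infty}\sum_N\nu_j(N)\,\big|A_N(f_1,\ldots,f_k)(x)-A_\infty(x)\big|=0 .
\end{equation}
In particular, for almost all $x$ the averages (\ref{e:avg}) tend to $A_\infty(x)$ along a set of $N$ of logarithmic density one, and
\[
 \lim_{N\to\infty}\frac1{\log N}\sum_{n=1}^N\frac1n\prod_{i=1}^kf_i(T_i^{P_i(n)}x)=A_\infty(x).
\]
\end{thm}

The last two assertions follow from (\ref{e:main}) with $\nu_j(N)$ proportional to $1/N$, and summation by parts. One also gets convergence almost everywhere along any sequence $N_j\to\infty$ with $N_{j+1}\ge N_j^{1+c}$, $c>0$.

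Theorem \ref{main} falls short of the conjecture, and does not contain Theorem \ref{comm}: we do not prove convergence along all $N$. To reach accuracy $\delta$ our argument needs $\log N$ to be quasi-polynomial in $1/\delta$, and the resulting errors are not summable over lacunary $N$.

Most of the work goes into the following inverse theorem. For commuting transformations it is known, with polynomial bounds \cite{P,KMPWW}.

\begin{thm}\label{inverse}
There is $C\ge1$ with the following property. Let $0<\delta\le\frac1{10}$, and put $\cQ=\cQ(\delta)=\exp(\log^C(1/\delta))$. Suppose that $|f_i|\le1$, $N\ge\cQ$ and $\|A_N(f_1,\ldots,f_k)\|_1\ge\delta$. Then for each $i$ there are positive integers $q\le\cQ$ and $M\ge N^{d_i}/\cQ$ such that
\[
 \Big\|\frac1M\sum_{m=1}^MT_i^{qm}f_i\Big\|_2\ge\frac1\cQ .
\]
\end{thm}

It also makes Leibman's recurrence theorem quantitative for distinct powers.

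\begin{thm}\label{rec}
For every measurable $A\subset X$ and $0<\epsilon<1$ there is $n$ with $1\le n\le\exp\exp(C\epsilon^{-2})$ such that
\[
 \mu\big(A\cap T_1^{-n^{d_1}}A\cap\dots\cap T_k^{-n^{d_k}}A\big)\ge\mu(A)^{k+1}-\epsilon .
\]
\end{thm}

We deduce Theorem \ref{main} from Theorem \ref{inverse} by a decomposition according to denominators and a chaining argument, both in the spirit of \cite{Bo1,KMT}.

The proof of Theorem \ref{inverse} has two parts. First we control $f_i$ by a Gowers norm along $T_i$. This uses Bergelson's PET induction \cite{B}, in the order found by Walsh \cite{W}, and the replacement of a function by its dual (``stashing'' in \cite{Ma}). It is a non commutative counterpart of concatenation \cite{TZ,KKL} and of seminorm smoothing \cite{FKu}. The new point is to make the configuration tangent to $T_i$ at the origin, and then push it down a subnormal series.

Next we replace the functions by nilsequences \cite{LSS} and lower their step by Leng's method \cite{Len}. As in \cite{FK}, the obstructions are relations between polynomial phases. We exclude them by lifting them to the reals on a finite configuration in the group.

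\section{Proof of Theorem \ref{main}}

We assume Theorem \ref{inverse}. We may suppose that $|f_i|\le1$ and $P_i(0)=0$. We write $[N]$ for the set of positive integers up to $N$, and $\E$ for an average.

\begin{ntt}\label{blocks}
Replace $X$ by $X\times\hZ^k$, where $\hZ$ is the group of profinite integers. Let $T_i$ add $1$ to the $i$-th new coordinate $\zeta_i$ and fix the others. An {\em $i$-block of length $L$} is a set $\{T_i^mx:0\le m<L\}$ with $\zeta_i(x)\equiv0\pmod L$. For $Q\mid L$, let $E_i^{Q,L}h(x)$ be the mean of $h$ over those points of the block of $x$ which have the same $\zeta_i$ as $x$ modulo $Q$.
\end{ntt}

The operator $E_i^{Q,L}$ is a conditional expectation. For $l\ge4$ put $Q_l=\lceil\cQ(2^{-l})\rceil!$.

\begin{lma}\label{L:uniform}
Let $|h_1|,\ldots,|h_k|\le2$ and $N\ge Q_l$. If for some $i$ we have $E_i^{Q_l,L}h_i=0$ and $N^{d_i}\ge Q_lL$, then $\|A_N(h_1,\ldots,h_k)\|_1\le2^{k-l}$.
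\end{lma}

\pf
Otherwise apply Theorem \ref{inverse} to the functions $h_j/2$ with $\delta=2^{-l}$. As $q\mid Q_l$, complete blocks contribute nothing to $\sum_{m\le M}T_i^{qm}h_i$. Hence $|\E_{m\in[M]}T_i^{qm}h_i/2|\le2L/M\le2\cQ/Q_l<1/\cQ$, a contradiction.
\epf

Let $\rho=2^{1/(4d)}\le1+\frac1{4d}$ and $N_j=2^{\rho^j}$. After subdividing the intervals in the theorem, we may assume that $\nu_j$ lives on $[N_j,N_{j+1})$. We consider only large $j$, and set
\[
 l(j)=\lceil2\log_2j\rceil,\qquad L_{i,j}=Q_{l(j)}\,2^{\lfloor(d_i-1/2)\rho^j\rfloor}.
\]
Then $L_{i,j}\mid L_{i,j+1}$. Also $Q_{l(j)}=N_j^{o(1)}$, because $\log\log Q_{l(j)}\le(\log j)^{O(1)}$.

For $l\le l(j)$ define $\Phi^l_{i,j}(x)\in L^2(\hZ)$ as follows. Its value at $z$ is the mean of $f_i$ over the points with $\zeta_i\equiv z\pmod{Q_l}$ in the $i$-block of length $L_{i,j}$ through $x$. As a sequence in $j$ this is a reverse martingale with values in the unit ball of $L^2(\hZ)$. Its limit $\Phi^l_{i,\infty}$ satisfies
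\[
 \Phi^l_{i,\infty}(x)(\zeta_i+m)=T_i^m\E(f_i\,|\,I(T_i^{Q_l}))(x),
\]
by the mean ergodic theorem. For functions $\phi_i$ on $\hZ$ put
\[
 B_x(\phi_1,\ldots,\phi_k)=\int_{\hZ}\prod_{i=1}^k\phi_i(\zeta_i(x)+P_i(z))\,dz .
\]

Let $N_j\le N<N_{j+1}$ and $g_i=E_i^{Q_{l(j)},L_{i,j}}f_i$. By Lemma \ref{L:uniform} and telescoping,
\begin{equation}\label{e:approx}
 \|A_N(f_1,\ldots,f_k)-A_N(g_1,\ldots,g_k)\|_1\ll j^{-2}.
\end{equation}
As $n$ runs over $[N]$, the block of $T_i^{P_i(n)}x$ changes $O(1+N^{d_i}/L_{i,j})=O(NN_j^{-1/4})$ times. Cutting $[N]$ into intervals of length $Q_{l(j)}$, we get
\begin{equation}\label{e:model}
 A_N(g_1,\ldots,g_k)(x)=\E_{n\in[N]}B_x\big((\Phi^{l(j)}_{i,j}(T_i^{P_i(n)}x))_{i\le k}\big)+O(N_j^{-1/5}).
\end{equation}

Fix any integers $1\le n_j\le N_{j+1}$, and write
\[
 \Psi^l_{i,j}(x)=\Phi^l_{i,j}(T_i^{P_i(n_j)}x),\qquad
 b^l_j(x)=B_x(\Psi^l_{1,j}(x),\ldots,\Psi^l_{k,j}(x)).
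\]
It is enough to show that $b_j^{l(j)}\to A_\infty$ almost everywhere. Indeed, choose the $n_j$ independently, by drawing $N$ from $\nu_j$ and then $n_j$ from $[N]$. Then (\ref{e:main}) follows from Fubini's theorem, dominated convergence, (\ref{e:approx}) and (\ref{e:model}).

Choose a constant $e$ with $L_{i,j+e}\ge N_{j+1}^{d_i+1}$. The points $x$ and $T_i^{P_i(n_j)}x$ lie in the same block of this length, outside a set of measure $O(1/N_j)$. Orthogonality of martingale differences therefore gives
\begin{equation}\label{e:square}
 \sum_j\int\|\Psi^l_{i,j}(x)-\Phi^l_{i,j+e}(x)\|_2^2\,d\mu\ll1,
\end{equation}
uniformly in $l$. So for fixed $l$ we have $\Psi^l_{i,j}\to\Phi^l_{i,\infty}$ and $b^l_j\to A^{(Q_l)}$ almost everywhere. The next proposition gives $\int\limsup_j|b_j^{l(j)}-A^{(Q_l)}|\,d\mu\ll2^{-cl}$, and letting $l\to\infty$ finishes the proof.

\subsection{The maximal inequality}

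\begin{pro}\label{P:max}
There is $c>0$ such that for all large $l$
\[
 \int\sup_{j:\,l(j)\ge l}|b^l_j-b^{l-1}_j|\,d\mu\ll2^{-cl}.
\]
\end{pro}

\pf
We may restrict $j$ to a finite range. By telescoping it suffices to bound $\sup_j|B_x(\psi_{1,j},\ldots,\psi_{k,j})|$. Here $\psi_{i,j}=\Psi^l_{i,j}-\Psi^{l-1}_{i,j}$ for one index $i=i_0$, and each of the other sequences is $\Psi^l_{i,j}$ or $\Psi^{l-1}_{i,j}$.

Put $L_0=Q_l^{2d+1}$. The $i$-blocks of length $L_0$ on which some $\psi_{i,j}$ is not constant have total measure at most $\sum_jL_0/L_{i,j}\ll2^{-l}$. We set all $\psi_{i,j}$ equal to zero there. In the rest of the proof, blocks have length $L_0$.

On each $i$-block choose a maximal $\eta$-separated subset $S_i(\eta)$ of $\{\psi_{i,j}\}_j\subset L^2(\hZ)$. For $0<\eta\le1$ we have
\begin{equation}\label{e:net}
 \int|S_i(\eta)|\,d\mu\ll\eta^{-2}.
\end{equation}
Indeed, stop the martingale each time it has moved by $\eta/10$. By orthogonality the expected number of stops is $O(\eta^{-2})$. By (\ref{e:square}), so is the expected number of $j$ for which $\Psi_{i,j}$ is further than $\eta/10$ from $\Phi_{i,j+e}$.

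Let $\sigma_i\phi(\zeta)=\int\phi(\zeta+P_i(z))\,dz$. There is $p>2$ with $\|\sigma_i\phi\|_p\ll\|\phi\|_2$. To see this, restrict $\sigma_i$ to the frequencies with denominator in $[R,2R)$. This piece has norm $O(R^{-c})$ on $L^2$ by Weyl's inequality, and norm $O(R)$ from $L^2$ to $L^\infty$. Now interpolate and sum over dyadic $R$.

Join each point of $S_i(2^{-r-1}\eta)$ to a nearest point of $S_i(2^{-r}\eta)$, for $r\ge0$. This leads from each $\psi_{i,j}$ to a point $\psi'_{i,j}\in S_i(\eta)$. On a block $\zeta_i$ is uniformly distributed modulo $Q_l$. Bounding a maximum by an $\ell^p$ sum, and using (\ref{e:net}),
\[
 \int\sup_j\sigma_i|\psi_{i,j}-\psi'_{i,j}|(\zeta_i)\,d\mu
 \ll\sum_{r\ge0}2^{-r}\eta\int|S_i(2^{-r-1}\eta)|^{1/p}d\mu\ll\eta^{1-2/p}.
\]
At this cost we may replace each $\psi_{i,j}$ by $\psi'_{i,j}$.

Outside a set of measure $O(\eta)$, each $S_i(\eta)$ has at most $\eta^{-3}$ elements. Number them on every block, and choose one number for each $i$. This gives at most $\eta^{-3k}$ tuples $(\phi_1(x),\ldots,\phi_k(x))$, with $\phi_i$ constant on $i$-blocks.

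For such a tuple put $h_i(x)=\phi_i(x)(\zeta_i(x))$ and $N=Q_l^2$. Then $B_x(\phi_1,\ldots,\phi_k)=A_N(h_1,\ldots,h_k)(x)$ outside a set of measure $O(N^d/L_0)=O(1/Q_l)$. Since $E_{i_0}^{Q_{l-1},Q_l}h_{i_0}=0$, Lemma \ref{L:uniform} shows that this function has $L^1$ norm $O(2^{-l})$. In all we get the bound $O(\eta^{1-2/p}+\eta^{-3k}2^{-l})$, and we take $\eta=2^{-l/(6k)}$.
\epf

\section{Proof of Theorem \ref{rec}}

This is an energy increment argument, as in \cite{PPS}. Let $f=1_A$. Choose $l\ge4$ minimal with $k2^{k-l}\le\epsilon/3$ and $Q:=Q_l\ge3k/\epsilon$. Put
\[
 J=\lceil9k^3\epsilon^{-2}\rceil,\qquad q_0=1,\qquad q_{j+1}=Qq_j^d,\qquad R=q_J .
\]
Let $g_{i,j}=E_i^{q_j,L}f$ with $L=R^{2(J+1-j)d_i}$. These are conditional expectations on $\sigma$-algebras which increase with $j$. So there is $j<J$ with $\|g_{i,j+1}-g_{i,j}\|_2\le\epsilon/(3k)$ for all $i$.

Let $N=R^{2(J-j)+1}$, and consider
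\[
 \E_{n\in[N]}\int f\prod_iT_i^{(q_jn)^{d_i}}f\,d\mu .
\]
Apply the proof of Lemma \ref{L:uniform} to the transformations $T_i^{q_j^{d_i}}$. As $Qq_j^{d_i}\mid q_{j+1}$, we may replace the $i$-th function by $g_{i,j+1}$ for all $i$, with total error at most $\epsilon/3$. With another such error we replace $g_{i,j+1}$ by $g_{i,j}$. Finally $T_i^{(q_jn)^{d_i}}g_{i,j}=g_{i,j}$ outside a set of measure at most $(q_j/R)^{d_i}\le1/Q$.

The average is therefore at least $\int f\prod_ig_{i,j}\,d\mu-\epsilon$. By Chu's inequality \cite{C}, $\int f\prod_{i\le k}\E(f|\mathcal A_i)\ge(\int f)^{k+1}$ for $f\ge0$ and any $\sigma$-algebras $\mathcal A_i$. As $q_jN\le R^{2J+2}\le\exp\exp(C\epsilon^{-2})$, the theorem follows.
\epf

\section{Proof of Theorem \ref{inverse}}

Group elements act on functions, and are multiplied as operators. We may again assume that $P_i(0)=0$.

\subsection{Elimination}

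Fix $b\ge2$. Given group elements $v_1,v_2,\ldots$ and integers $m_{l,a}$, $0\le a<b$, put
\[
 \gamma_\omega=v_l^{m_{l,\omega_l}}\cdots v_1^{m_{1,\omega_1}}\qquad\mbox{for }\omega\in\{0,\ldots,b-1\}^l .
\]

\begin{lma}\label{L:PET}
Let $\tau_1,\ldots,\tau_r$ generate a nilpotent group. There are $v_1,\ldots,v_S$, depending on the $m_{l,a}$, for which the following hold identically in the $m_{l,a}$. The number $S$ depends only on $r$, $b$ and the step.
\begin{enumerate}
\item Each $v_l$ equals $\gamma_\omega\tau_{t}\gamma_\omega^{-1}$ for some $t=t_l$ and some $\omega$ of length $l-1$.
\item For every $t$ and every $\omega$ of length $S$, there is $l$ such that $v_l=\gamma_{\omega'}\tau_t\gamma_{\omega'}^{-1}$, where $\omega'=(\omega_1,\ldots,\omega_{l-1})$.
\end{enumerate}
\end{lma}

\pf
Work in the group $\mathcal G$ of functions of the $m_{l,a}$ with values in the free nilpotent group on the $\tau_t$. Let $\mathcal G^i$ be its lower central series. Start with $\Sigma=\{\tau_1,\ldots,\tau_r\}$. At move $l$ choose $v_l\in\Sigma$, and replace $\Sigma$ by
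\[
 \bigcup_a v_l^{m_{l,a}}(\Sigma\setminus\{v_l\})v_l^{-m_{l,a}} .
\]
We must reach the empty set. We claim that for any coset $Z$ of $\mathcal G^i$, finitely many moves with $v_l\in Z$ make $\Sigma\cap Z$ empty. Such a move conjugates the complement of $Z$ into itself, and conjugates each coset of $\mathcal G^{i+1}$ contained in $Z$ into itself. If $\mathcal G^i$ is trivial, one move suffices. Otherwise we empty the finitely many occupied cosets of $\mathcal G^{i+1}$ in $Z$ one after another, by downward induction on $i$. The case $i=1$ proves the lemma.
\epf

Take $b=2$ and $m_{l,0}=0$, and let $m_l=m_{l,1}$ be the difference of two independent uniform elements of $[R]$. Let $W$ and $F_t$ be real functions bounded by $1$, with $\tau_tF_t=F_t$. Then
\begin{equation}\label{e:elim}
 \Big|\int W\prod_tF_t\Big|^{2^S}\le\E_{m_1,\ldots,m_S}\int\prod_{\omega\in\{0,1\}^S}\gamma_\omega W .
\end{equation}
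Indeed, at move $l$ use $|\int FY|\le\|\E_{m\in[R]}v_l^mY\|_2$, where $F$ is the product of the factors attached to $v_l\in\Sigma$. These factors are $v_l$-invariant.

\subsection{Control by a Gowers norm}

In this subsection $G$ is a fixed finitely generated torsion free nilpotent group acting on $X$, and $T\ne1$ is an element which is not a proper power. Functions are real and bounded by $1$. We let $M\ge\delta^{-C}$ with $C$ large. Exponents $O(1)$ do not depend on $M$.

\begin{ntt}
\begin{enumerate}
\item A rational number is {\em moderate} if its numerator and denominator are at most $\delta^{-O(1)}$ in absolute value.
\item A {\em system} consists of maps $g_0=1,g_1,\ldots,g_r:\Z^a\to G$ and a box $\Omega\subset\Z^a$. Here $r,a$ are bounded, and the $\log g_t$ are polynomials of bounded degree with moderate coefficients. The box has sides at least $\delta^{O(1)}M$, and lies within $\delta^{-O(1)}M$ of the origin.
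\item A function $u$ {\em correlates} with the system if for some $f_1,\ldots,f_r$
\[
 \Big|\E_{\bn\in\Omega}\int u\prod_{t=1}^rg_t(\bn)f_t\Big|\ge\delta^{O(1)} .
\]
\item If $g(0)=1$, the {\em linear part} of $g$ is that of $\log g$. The system is {\em tangent} if $g_t(0)=1$ and the linear part of $g_t$ is $\kappa_t(\bn)\log T$, where $\kappa_0,\ldots,\kappa_r$ are distinct linear forms.
\end{enumerate}
\end{ntt}

Linear parts add when maps are multiplied. We use three operations.

\medskip\noindent
{\em Generic choice.} Suppose that a correlation is averaged over boundedly many independent integer parameters, each taking any one value with probability at most $1/R$. Let $R$ be a large enough power of $1/\delta$. Then we can fix the parameters, keep half of the correlation, and avoid the zeros of any given nonzero polynomial of bounded degree.

\medskip\noindent
{\em Eliminating factors.} Let $\phi_t$ be a permutation of the lattice of variables. The factor $g_t(\bn)f_t$ is invariant under $\tau_t=g_t\phi_tg_t^{-1}$, and
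\[
 \tau_t^m=g_t(\bn)\,g_t(\phi_t^m\bn)^{-1}\,\phi_t^m .
\]
We call $g_t(\bn)g_t(\phi_t^m\bn)^{-1}$ a {\em displacement}.

Our $\phi_t$ will be translations, or maps $(y,\mathbf z)\mapsto(y+q,\mathbf z+\pi(y))$ with $\pi$ a polynomial of bounded degree. Then the $\tau_t$ generate a nilpotent group of bounded step. Indeed, weight the variables so that each $\phi_t-1$ lowers degrees, and let $D$ bound the degrees of the $\log g_t$. For a polynomial $p$ and a vector $V$ in the $j$-th term of the lower central series, give $pV$ the order $j(D+1)-\deg p$. The terms that occur have $\deg p\le jD$. Brackets add orders, and $\phi_t-1$ raises them.

So (\ref{e:elim}) applies on $X\times\Omega$, with $R=\delta^{-O(1)}$. There is a negligible error, provided that the words in the $\phi_t$ which occur move points by a sufficiently small fraction $\delta^{O(1)}$ of the sides of $\Omega$. Each $\gamma_\omega$ is a product of boundedly many displacements, followed by a word in the $\phi_t$. If $W=u$ does not depend on the variables, the outcome is a correlation in which every function is $u$.

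\medskip\noindent
{\em Lengthening words.} Given maps $g_0=1,g_1,\ldots,g_r$ of a random variable $\xi$, a {\em letter} is a map $g_t^{-1}g_{t'}$ with $t\ne t'$.

\begin{lma}\label{L:words}
Suppose that $|\E_\xi\int\prod_{t=0}^rg_t(\xi)f_t|\ge\delta$, and let $J$ be bounded. Then
\[
 \Big|\E_{\xi_1,\xi_2,\ldots}\int f_0\prod_\alpha w_\alpha f'_\alpha\Big|\ge\delta^{O(1)},
\]
with boundedly many factors and independent copies $\xi_i$ of $\xi$. Each $f'_\alpha$ is one of the $f_t$. Each $w_\alpha$ is a product of at least $J$ letters, evaluated at different $\xi_i$.
\end{lma}

\pf
Put $w_0=1$. We maintain the property that for $\alpha\ne\beta$, the map $w_\alpha^{-1}w_\beta$ is a nonempty product of letters at different $\xi_i$. Choose $\alpha\ne0$ with $w_\alpha$ shortest. Compose with $w_\alpha^{-1}$, remove $f'_\alpha$ by the Cauchy--Schwarz inequality, and compose with $w_\alpha$ again. The other words remain. The new words are $w_\alpha\cdot w_\alpha^{-1}w_\beta$, $\beta\neq\alpha$, with the second factor evaluated at fresh variables. They are longer than $w_\alpha$, and the property persists. Repeat.
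\epf

For a polynomial map $g$, let $\mathcal V(g)$ be the linear span in the Lie algebra of the vectors $(\partial_\bw g)(\bj)g(\bj)^{-1}$, where $\bj,\bw\in\Z^a$.

\begin{lma}\label{L:tangent}
Suppose that $u$ correlates with a system such that $\log T\in\mathcal V(g_t)$ for all $t\ge1$. Then $u$ correlates with a tangent system, with all functions equal to $u$.
\end{lma}

\pf
Let $\bj,\bw\in[R]^a$ and $U\in[M/K]$ be random, where $R$ and then $K$ are large powers of $1/\delta$. Replace $\bn$ by $\bn+\bj$, and eliminate all factors other than $u$, using the translation by $U\bw$. The resulting maps equal $1$ at $(\bn,U)=0$. As functions of $(\bn,U)$, their letters have linear parts $UV$, with
\[
 V=\sum_l(\omega_l-\omega'_l)\,m_l\,(\partial_\bw g_{t_l})(\bj)g_{t_l}(\bj)^{-1},\qquad\omega\ne\omega' .
\]
The values of each such polynomial $V(\bj,\bw,\mathbf m)$ span a space containing $\log T$.

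Apply Lemma \ref{L:words} with $\xi=(\bj,\bw,\mathbf m,\bn,U)$. Take $J$ so large that every word contains some letter at least $\dim G$ times. Choose all the $\bj_i,\bw_i,\mathbf m_i$ generically. Then each word has a linear part $\sum U_iV_i$ with $\log T$ in the span of the $V_i$. So there are moderate integers $c_i$ for which $\sum c_iV_i$ is a nonzero multiple of $\log T$.

Take a new variable $U'\in[M/K']$, with $K'$ a large power of $K$. Eliminate all the words, using for each one its translation $U_i\mapsto U_i+c_iU'$. The linear parts of the new maps have the form $\sum_l\omega_lm_l\kappa'_l\,U'\log T$, with all $\kappa'_l\ne0$. They are distinct for a generic choice of the $m_l$.
\epf

\begin{lma}\label{L:descent}
Let $\lambda:G\to\Z$ be a homomorphism, and let $b\ge2$. Suppose that $u$ correlates with a tangent system such that $\deg\lambda(g_t)\le b$ for all $t$. Then it correlates with a tangent system for which these degrees are less than $b$, with all functions equal to $u$.
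\end{lma}

\pf
The {\em top part} of a map $g$ will mean the homogeneous part of degree $b$ of $\lambda(g)$. Let $p_t$ be the top part of $g_t$. Fix a bounded $\bw\in\Z^a$ at which the $\kappa_t$ take distinct values, and at which distinct $p_t$ take distinct values.

\smallskip\noindent
{\em Step 1.} Put $f_0=u$. By the Cauchy--Schwarz inequality we may replace $f_1,\ldots,f_r$, in turn, by their duals. So we may assume that for each $t\ge1$ there are functions $f'_{t'}$ with
\begin{equation}\label{e:dual}
 f_t=\E_{\bn\in\Omega}\prod_{t'\ne t}(g_t^{-1}g_{t'})(\bn)f'_{t'} .
\end{equation}

Choose moderate integers $K,R_1,R_2,K'$, each a sufficiently large power of $1/\delta$ and of its predecessors. The lower bounds for the correlations below do not depend on them. Let $\bY=(\bH,\bH',U)$ range over the integer points of $K^{-1}\Omega\times[M/K]^a\times[M/K']$, and let $y\in[R_1]$. Then
\[
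 \bn(\bY,y)=K\bH+\bH'+yU\bw
\]
is almost uniform on $\Omega$, and we substitute it for $\bn$ in the correlation. We regard $\bY$ as part of the probability space, with $G$ acting trivially on it.

\smallskip\noindent
{\em Step 2.} We replace $f_1,\ldots,f_r$ in turn once more. At stage $t$ the correlation has the form $\int Ff_t$, where $F$ is a function of $(x,\bY)$. By (\ref{e:dual}), $F$ correlates with the maps $g_t^{-1}g_{t'}$, in a variable $\bn\in\Omega$ which is independent of $\bY$.

Let $\ell$ be a linear form with random coefficients in $[R]$, $R=\delta^{-O(1)}$, and put $h=\ell(\bY)$. Let $W$ be the product of $F$ and the factors with $p_{t'}=p_t$. Eliminate all other factors, using the translation $\bn\mapsto\bn+h\bw$, and choose the $m_l$ generically. The result is a product of translates $\gamma_\omega W$. Keep $W$, eliminate the factors of its other translates in the same way, and continue until $b-1$ rounds have been done.

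We follow the top parts, as polynomials in $(\bn,h)$. Suppose that the factors to be eliminated have top parts $h^{b-\beta}\pi(\bn,h)$, with $\pi$ a form of degree $\beta$ and $\pi(\bw,0)\ne0$. At first this holds with $\beta=b$. A displacement then has top part $h^{b-\beta+1}\pi'$, with $\pi'(\bw,0)=-m\beta\pi(\bw,0)$. For $\gamma_\omega$ the corresponding number is $-\beta\sum_l\omega_lm_l\pi_{t_l}(\bw,0)$. For generic $m_l$ these numbers are distinct. So the hypothesis passes from $\beta$ to $\beta-1$.

After the last round, each letter is therefore of one of two kinds.
\begin{enumerate}
\item[(i)] It joins different translates of $W$. Replacing $\bn$ by $\bn+zU\bw$ adds $\theta zUh^{b-1}$ to its top part, where $\theta\ne0$ is moderate.
\item[(ii)] It joins two factors of one translate of $W$. Its top part is zero, and the same replacement adds a nonzero multiple of $zU\log T$ to its linear part.
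\end{enumerate}
All these maps equal $1$ at the origin, and their linear parts are multiples of $\log T$.

Let $J$ be the dimension of the space of forms of degree $b-1$ in $\bY$. Apply Lemma \ref{L:words} with $\xi=(\ell,\bn)$, and choose the $\ell_i$ generically, as specified below. Then $F$ has inner product at least $\delta^{O(1)}$ in absolute value with $\E_{\bn_1,\bn_2,\ldots}\prod_\alpha w_\alpha f'_\alpha$. We take this function of $(x,\bY)$ as the new $f_t$.

To specify the choice, consider a word with letters of kind (i) only, and number its first $J$ letters $1,\ldots,J$. Powers of linear forms span the space of forms, so generically the $\ell_i^{b-1}$, $i\le J$, are a basis. Then there are polynomials $\pi_i\in\Q[y]$ with
\begin{equation}\label{e:absorb}
 p_t(\bn(\bY,y))-p_t(\bn(\bY,0))=\sum_{i=1}^J\pi_i(y)\,\theta_iU\ell_i(\bY)^{b-1}.
\end{equation}
Replacing $\bn_i$ by $\bn_i+z_iU\bw$ adds $c_iz_iU\log T$ to the linear part, where $c_i$ does not depend on the $\ell_i$. We require also that
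\begin{equation}\label{e:nonzero}
 \kappa_t(\bw)-\sum_{i=1}^Jc_i\pi_i'(0)\ne0 .
\end{equation}
This holds generically. Indeed $\kappa_t(\bw)\ne0$, while the $\pi_i'(0)$ are rational functions of $(\ell_1,\ldots,\ell_J)$ which are homogeneous of degree $1-b<0$.

\smallskip\noindent
{\em Step 3.} Expand the new functions $f_t$, and replace every $\bn_i$ by $\bn_i+z_iU\bw$ with $z_i\in[R_2]$. The factors other than $u$ are now $g_t(\bn(\bY,y))w_\alpha f'_\alpha$, where $f'_\alpha$ depends only on $(x,\bY)$. To each factor we attach a permutation of the variables $(y,\mathbf z)$. If $w_\alpha$ has a letter of kind (ii), say at $\xi_i$, take $z_i\mapsto z_i+1$. Otherwise take
\[
 y\mapsto y+q,\qquad z_i\mapsto z_i-\pi_i(y+q)+\pi_i(y)\quad(i\le J),
\]
where $q\le K^{O(1)}$ clears the denominators. By (ii), or by (\ref{e:absorb}) and (\ref{e:nonzero}), this permutation preserves the top part of the factor and does not preserve its linear part. Both parts are now taken in the variables $(\bY,\bn_1,\bn_2,\ldots)$.

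Eliminate all these factors. The choice of $R_1$ and $R_2$ makes this legitimate. Every displacement has top part zero, and its linear part is a multiple of $U\log T$. The linear parts of $\gamma_\omega$ and $\gamma_{\omega'}$, $\omega\neq\omega'$, are different polynomials in $(y,\mathbf z,\mathbf m)$. To see this, set $m_l=1$ at one index with $\omega_l\ne\omega'_l$, and $m_l=0$ at the others. A generic choice of $(y,\mathbf z,\mathbf m)$ gives the required system, in the variables $(\bY,\bn_1,\bn_2,\ldots)$.
\epf

\begin{pro}\label{P:cyclic}
Under the hypothesis of Lemma \ref{L:tangent} there are boundedly many distinct nonzero integers $c_t$, with $|c_t|\le M^{O(1)}$, such that $|\int u\prod_tT^{c_t}u|\ge\delta^{O(1)}$.
\end{pro}

\pf
Start from a tangent system. If $G\ne\langle T\rangle$, then $G$ is not cyclic, and there is a homomorphism $\lambda$ of $G$ onto $\Z$ with $\lambda(T)=0$. By tangency, $\lambda(g_t)$ has no terms of degree $0$ or $1$. Repeated use of Lemma \ref{L:descent} thus gives a tangent system with values in $\ker\lambda$. By induction on $\dim G$ we reach a tangent system in $\langle T\rangle$. Now choose its variables generically.
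\epf

We return to $T_1,\ldots,T_k$, and adjoin new coordinates as in Notation \ref{blocks}. From now on $i$-blocks have length $L_i=C_0N^{d_i}$, where the integer $C_0$ is such that $|P_i(n)|\le L_i/8$ on $[N]$. Gowers norms on intervals are normalized.

\begin{pro}\label{P:gowers}
There is $s\ge1$ with the following property. Let $|f_j|\le1$, $\|A_N(f_1,\ldots,f_k)\|_1\ge\delta$ and $N\ge\delta^{-C}$. Then for each $i$, the $i$-blocks on which $f_i$ has $U^{s+1}$ norm at least $\delta^{O(1)}$ cover a set of measure at least $\delta^{O(1)}$.
\end{pro}

\pf
We may assume that the functions are real, and regard the $T_j$ as generators of a free nilpotent group. Put $P_0=0$, $T_0=1$ and $g_j(n)=T_i^{-P_i(n)}T_j^{P_j(n)}$. For some $f_0$, the quantity $\E_{n\in[N]}\int f_i\prod_{j\ne i}g_j(n)f_j$ is at least $\delta^{O(1)}$.

Let $M=\lceil\delta^{-C'}\rceil$, where $C'$ is large and $C$ is much larger. Substitute $n=n_0+Hn_1$, with
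\[
 H\in[N/M],\qquad n_0\in[M/\eta],\qquad M\le n_1\le(1+\eta)M .
\]
For a sufficiently small $\eta=\delta^{O(1)}$ this is almost uniform on $[N]$. Let $G$ be generated by the maps $H\mapsto T_j^{H^r}$, $0\le r\le d$. It acts on $X\times[N/M]$. The maps $\tilde g_j(n_0,n_1)=g_j(n_0+Hn_1)$ form a system in $G$, with which $f_i$ correlates. Let $T$ be the map $H\mapsto T_i^{H^{d_i}}$.

We check that $\log T\in\mathcal V(\tilde g_j)$. With $X_j=\log T_j$ we have
\[
 v_j:=g_j'g_j^{-1}=-P_i'X_i+P_j'\,e^{-P_i\,\mathrm{ad}X_i}X_j .
\]
The space $\mathcal V(\tilde g_j)$ contains all $Hv_j(n_0+Hn_1)$. Taking the coefficient of $n_1^{d_i-1}$, it contains all $H^{d_i}v_j^{(d_i-1)}(n_0)$. For $j\ne0,i$, the polynomials $P_j'P_i^r$, $r\ge0$, have distinct degrees, none equal to $d_i-1$. So some linear functional on polynomials is nonzero on $P_i'$, and vanishes on these and on all polynomials of degree less than $d_i-1$. In bounded degree it is a combination of values of the $(d_i-1)$-st derivative. Applying it to $v_j$ gives $H^{d_i}X_i\in\mathcal V(\tilde g_j)$. The case $j=0$ is immediate.

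Proposition \ref{P:cyclic} now gives distinct nonzero moderate integers $c_t$ with
\[
 \Big|\E_{H\in[N/M]}\int f_i\prod_tT_i^{c_tH^{d_i}}f_i\Big|\ge\delta^{O(1)}.
\]
We use the one dimensional case of the main theorem of Kravitz, Kuca and Leng \cite{KKL}, in the following form. Let $|f|\le1$ be supported on $[L]$, let $c_t$ be distinct nonzero integers, and suppose that $\max|c_t|K^{d_i}\le L\le\delta^{-O(1)}K^{d_i}$, with $K$ at least a large power of $1/\delta$. If
\[
 \Big|\E_{m\in[L],H\in[K]}f(m)\prod_tf(m+c_tH^{d_i})\Big|\ge\delta^{O(1)},
\]
then $\|f\|_{U^{s+1}[L]}\ge\delta^{O(1)}$, with $s$ depending only on $d_i$ and the number of terms. (That theorem gives a box norm along progressions. Here they have density $\delta^{O(1)}$, so it is dominated by a Gowers norm with polynomial loss.)

Apply this to segments of $T_i$-orbits consisting of a moderate number of blocks. The triangle inequality then passes from segments to single blocks.
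\epf

\subsection{Relations between polynomial phases}

Let $m_i(x)\in[0,L_i)$ be the position of $x$ in its $i$-block. Let $X_0$ be the set where $L_i/4\le m_i\le3L_i/4$ for all $i$. Write $\|\alpha\|$ for the distance from $\alpha$ to $\Z$, and
\[
 \Big\|\sum_j\alpha_j\binom nj\Big\|_{C^\infty[N]}=\max_{j\ge1}N^j\|\alpha_j\| .
\]

\begin{pro}\label{P:phases}
For each $i$, attach to every $i$-block a real polynomial $R_i$ of degree at most $s$. Let $K\ge10$ and $N\ge K^C$. Suppose that
\[
 \Big\|\sum_iR_i(m_i(x)+P_i(n))\Big\|_{C^\infty[N]}\le K
\]
for all $x$ in a set $E\subset X_0$ of measure at least $1/K$. Then for some $x\in E$ and some $1\le q\le K^{O(1)}$, the blocks through $x$ satisfy $\|qR_i\|_{C^\infty[L_i]}\le K^{O(1)}$ for every $i$.
\end{pro}

\pf
Put $a_{i,r}(x)=R_i^{(r)}(m_i(x))/r!$ for $1\le r\le s$. Consider the coefficients of $n^{d_k},\ldots,n^{d_1}$ in $\sum_{i,r}a_{i,r}P_i(n)^r$, and solve successively for $a_{k,1},\ldots,a_{1,1}$. We obtain bounded integers $q_0\ne0$ and $c_{ijr}$ such that on $E$
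\begin{equation}\label{e:rel}
 \Big\|q_0a_{i,1}+\sum_{r\ge2,\ rd_j\ge d_i}c_{ijr}a_{j,r}\Big\|\ll KN^{-d_i},\qquad1\le i\le k .
\end{equation}
Say that $a$ is {\em $\epsilon$-rational} if $\|qa\|\le K^{O(1)}\epsilon$ on $E$, for some fixed $1\le q\le K^{O(1)}$. We allow $E$ to be shrunk boundedly many times, keeping measure at least $K^{-O(1)}$.

\smallskip\noindent
{\em Step 1. All $a_{i,r}$ are $N^{-1}$-rational.} By the pigeonhole principle for $q$, it suffices to find one point with the required bounds in any $E'\subset E$ of measure at least $1/(2K)$.

Apply Lemma \ref{L:PET} to $T_1,\ldots,T_k$ with $b=ks+1$, and with independent $m_{l,a}\in[K^{O(1)}]$. By Jensen's inequality, $\E\int\prod_\omega\gamma_\omega1_{E'}\ge\mu(E')^{b^S}$. So we can fix the $m_{l,a}$ such that the integral is positive, and $|m_{l,a}-m_{l,a'}|\ge C_1$ for $a\ne a'$. Here $C_1$ is a large constant. This gives points $x_\omega\in E'$, indexed by $\omega\in\{0,\ldots,b-1\}^S$.

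Fix $i$. For each $\omega$ take the first $l$ given by part 2 of the lemma for $T_i$, and let $\omega_l$ vary. This partitions the indices into groups of size $b$. The points of a group have the form $T_i^{m_{l,a}}y$, $0\le a<b$. As they lie in $X_0$, they are in one $i$-block. Within a group Taylor's formula gives
\begin{equation}\label{e:taylor}
 a_{i,r}(T_i^mx)=\sum_{r'\ge r}\binom{r'}rm^{r'-r}a_{i,r'}(x).
\end{equation}

Consider the homogeneous linear system in the unknowns $a_{i,r}(\omega)$ which consists of (\ref{e:taylor}) for all groups, and of the vanishing of the forms in (\ref{e:rel}) at every $\omega$. We claim that every {\em real} solution vanishes at some $\omega$.

On a group for $i$, a solution is given by $a_{i,r}=p^{(r-1)}(m_{l,a})/r!$, with $p$ a polynomial of degree less than $s$. If $p\ne0$, at most $s$ of the $m_{l,a}$ are within $C_1/3$ of a complex root of $p$. At the others, and everywhere if $p=0$,
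\[
 |a_{i,r}|\le(3s/C_1)\,|a_{i,1}|\qquad(r\ge2).
\]
As $ks<b$, there is $\omega$ at which this holds for all $i$. The equations at $\omega$ give $\max_i|a_{i,1}|\le\frac12\max_i|a_{i,1}|$, if $C_1$ is large. This proves the claim.

A real vector space is not a finite union of proper subspaces, so one $\omega$ serves for all solutions. Each $a_{i,r}(\omega)$ is therefore a rational combination of the equations. The system has bounded size and integer entries of size $K^{O(1)}$, so by Cramer's rule the coefficients have height $K^{O(1)}$. Our numbers $a_{i,r}(x_\omega)$ satisfy the equations modulo $1$ up to $O(K/N)$. Step 1 follows.

\smallskip\noindent
{\em Step 2.} We use \cite[Lemma 4.5]{GT}: if a polynomial $p$ of bounded degree lies modulo $1$ in an interval of length $\epsilon\le\eta/2$ at $\eta L$ points of $[L]$, then $\|qp\|_{C^\infty[L]}\ll\epsilon\eta^{-O(1)}$ for some $1\le q\ll\eta^{-O(1)}$. Apply it to a multiple of $R_i'$, on the blocks in which $E$ has density at least $K^{-O(1)}$. For $\epsilon\le1/N$ we get
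\begin{equation}\label{e:boot}
 a_{i,1}\mbox{ is $\epsilon$-rational}\quad\Longrightarrow\quad a_{i,r}\mbox{ is $\epsilon N^{-(r-1)d_i}$-rational}.
\end{equation}

Suppose that every $a_{j,r}$ is $N^{\beta-rd_j}$-rational, for an integer $\beta\ge1$. By Step 1 and (\ref{e:boot}) this holds for $\beta=d$. We improve $\beta$ to $\beta-1$ for $i=1,\ldots,k$ in turn. In (\ref{e:rel}), the terms with $rd_j>d_i$ are $N^{\beta-1-d_i}$-rational. The terms with $rd_j=d_i$ have $j<i$, and have already been improved. So $a_{i,1}$ is $\min(N^{-1},N^{\beta-1-d_i})$-rational, and (\ref{e:boot}) applies. The case $\beta=0$ is the proposition.
\epf

\subsection{Lowering the step}

We now let $\cQ$ denote $\exp(\log^C(1/\delta))$, where $C$ may increase boundedly many times. A quantity is {\em large} if its modulus is at least $1/\cQ$.

A {\em nilsequence of step $\sigma\ge1$} is a sequence $F(g(m)\Gamma)$ with $|F|\le1$. Here $g$ is a polynomial sequence for a filtration of bounded degree on a connected, simply connected nilpotent Lie group $\cN$ of step at most $\sigma$. The dimension is at most $\log\cQ$. The complexity of $\cN/\Gamma$ and the Lipschitz norm of $F$ are at most $\cQ$, in the sense of \cite{LSS}. The nilsequence is {\em vertical} if $F$ transforms by a character $\xi$ of height at most $\cQ$ under $\cN^\sigma$, the $\sigma$-th term of the lower central series. We quote four facts.
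\begin{enumerate}
\item[(N1)] A function bounded by $1$ with large $U^{s+1}[L]$ norm has large correlation with a nilsequence of degree and step $s$ (\cite[Theorem 1.2]{LSS}).
\item[(N2)] Up to any prescribed uniform error $1/\cQ$, a nilsequence is a sum of at most $\cQ$ vertical ones (Fourier expansion, see \cite{Len}).
\item[(N3)] Suppose that a vertical nilsequence has large mean on $[N]$, $N\ge\cQ$. Then there are at most $\dim\cN$ horizontal characters $\eta$ of height at most $\cQ$, with $\|\eta\circ g\|_{C^\infty[N]}\le\cQ$, such that $\xi$ vanishes on the $\sigma$-th term of the lower central series of their joint kernel (Leng \cite{Len}; see \cite[Theorem 5.4]{LSS}).
\item[(N4)] Given horizontal characters of height at most $\cQ$ with $\|\eta\circ g\|_{C^\infty[L]}\le\cQ$, one can write $g=\varepsilon g'\gamma$. Here $g'$ takes values in their joint kernel, $\varepsilon$ is $(\cQ,L)$-smooth, and $\gamma$ is $\cQ$-rational with period at most $\cQ$ modulo $\Gamma$ (the factorization lemma of \cite{Len}).
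\end{enumerate}

Suppose that in (N4) the character $\xi$ vanishes on the $\sigma$-th term of the lower central series of the kernel. Freeze $\varepsilon$ and $\gamma\Gamma$ on short progressions, and pass to the quotient of the kernel by that term. Then $[L]$ splits into at most $\cQ$ progressions of difference at most $\cQ$. On each of them the sequence is, up to a prescribed error $1/\cQ$, a nilsequence of step $\sigma-1$, or a constant if $\sigma=1$. We call such a sequence {\em reducible}. The indicator of such a progression is close in mean to a Lipschitz function of $(m/q,m/2L)$. So for $\sigma\ge2$ it can be absorbed into the nilsequence.

Say that a function in the $i$-th place has {\em step $\sigma$} if it is a nilsequence of step $\sigma$ on every $i$-block. It has {\em step $0$} if on every $i$-block it is a constant times the indicator of a progression of difference at most $\cQ$. Choices made block by block can be taken measurable, after approximating the functions by finitely valued ones. Put
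\[
 \Lambda(f_0,\ldots,f_k)=\int_{X_0}f_0\,A_N(f_1,\ldots,f_k)\,d\mu .
\]

\begin{pro}\label{P:step}
If $|f_j|\le1$ and $\Lambda(f_0,\ldots,f_k)$ is large, then any one $f_i$, $i\ge1$, can be replaced by a function of step $0$ so that $\Lambda$ stays large.
\end{pro}

\pf
Write $\Lambda=\int f_iD$. Then $\int\overline DD$ is large, so Proposition \ref{P:gowers} applies with $\overline D$ in place of $f_i$. By (N1) there is a function $\psi_i$ of step $s$ with $\int\psi_iD$ large. Thus any one function can be replaced by a function of step $s$.

Suppose that $\int\psi_iD$ is large, where $\psi_i$ has step $\sigma\ge1$. We show that the same holds for step $\sigma-1$. By (N2) we may assume that $\psi_i$ is vertical on each block. Discard some blocks and multiply the others by constants, so that $\psi_iD$ has large positive mean on every block where $\psi_i\ne0$. It suffices to show that $\psi_i$ is reducible on a set of these blocks of large measure. For then one of the pieces correlates with $D$ on each such block.

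Keeping $\psi_i$, replace the other $f_j$, $j\ge1$, by vertical functions $\psi_j$ of steps $\sigma_j\ge1$, with $\Lambda$ large. Put $\sigma_i=\sigma$ and $\sigma^*=\max\sigma_j$. For $x$ in a set $E\subset X_0$ of large measure, $A_N(\psi_1,\ldots,\psi_k)(x)$ is large. This is the mean of a vertical nilsequence of step $\sigma^*$ on $\prod\cN_j$, along the polynomial sequence $(g_j(m_j(x)+P_j(n)))_j$. So (N3) gives horizontal characters $\eta=\sum_j\eta_j$ of the product, depending on $x$.

There are at most $\cQ^{O(\log\cQ)}$ possible characters, which is again a bound of the form $\cQ$. Number them on each block. For each choice of numbers, apply Proposition \ref{P:phases}, with $R_j=\eta_j\circ g_j$, to the set of points where the relation holds and the conclusion fails. Taking $K$ to be a sufficiently large $\cQ$, these sets have total measure at most $\mu(E)/2$.

On the rest of $E$, every component $\eta_j$ of every character given by (N3) satisfies $\|q\eta_j\circ g_j\|_{C^\infty[L_j]}\le\cQ$ for some $1\le q\le\cQ$. The joint kernel of the components $\eta_j$ in $\cN_j$ lies in the joint kernel of the characters $\eta$. Hence, whenever $\sigma_j=\sigma^*$, the function $\psi_j$ is reducible on the block through $x$.

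If $\sigma=\sigma^*$ we are done. Otherwise $\sigma^*\ge2$. Choose a new $f_0$, supported on these points, for which $\Lambda$ is large. Split each $\psi_j$ of step $\sigma^*$ into its pieces, and use (N2) and the pigeonhole principle. This lowers $\sigma^*$, keeps $\Lambda$ large, and does not change $\psi_i$. After at most $s$ repetitions $\sigma^*=\sigma$.
\epf

\noindent{\em Proof of Theorem \ref{inverse}.}
The given functions do not depend on the adjoined coordinates, and $\mu(X_0)\gg1$. So $\Lambda(f_0,\ldots,f_k)$ is large for some $f_0$. Keep $f_i$, and replace the other $f_j$, $j\ge1$, one at a time by functions of step $0$.

For each $x\in X_0$, the interval $[N]$ now splits into $O(1)$ intervals on which the weight $\prod_{j\ne i}f_j(T_j^{P_j(n)}x)$ is periodic, with a period $q\le\cQ$. By the pigeonhole principle we may fix $q$. Partition $[N]$ into progressions of difference $q$ and length about $N/\cQ$, with this $\cQ$ sufficiently large. For each $x$ the weight is constant on all but $O(q)$ of them. Hence for one such progression $I$, the norm $\|\E_{n\in I}T_i^{P_i(n)}f_i\|_2$ is large.

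By the spectral theorem and Weyl's inequality, there is $1\le q'\le\cQ$ such that the spectral measure of $f_i$ gives large mass to $\{\theta:\|q'\theta\|\le\cQ N^{-d_i}\}$. Take $M=\lfloor N^{d_i}/(100\cQ)\rfloor$. Then $\|\E_{m\in[M]}T_i^{q'm}f_i\|_2$ is large.
\epf

\end{document}
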